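\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\rr}{\widetilde{r}_{Rm}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\claim}[1]{\smallskip\noindent\textbf{#1:} }

\begin{document}
\title[Extension and Volume Collapse]{Ricci Flow with Ricci Curvature Bounded Below: Extension and Volume Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Ricci flow of any dimension extends smoothly past a finite time $T$ if its Ricci curvature is bounded below and its volume stays away from zero. This answers a question of Chen and Yuan. If the Ricci curvature is bounded below and a singularity does form, then near time $T$ the scalar curvature is everywhere at least $c/(T-t)$ and the volume is at most $C(T-t)$. Both rates are sharp. The extension theorem follows from a scale-invariant criterion which allows $Rc\geq-\epsilon/(T-t)$. The main tool is a Liouville theorem for nonnegative linearized Ricci tensors on singular Ricci-flat spaces.
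\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{n},(g_{t})_{t\in[0,T)})$ be a Ricci flow on a closed connected manifold, with $n\geq3$ and $T<\infty$. We ask whether the flow can become singular at time $T$ if, for some $A<\infty$ and all $t$,
\begin{align}
Rc(g_{t})&\geq-Ag_{t},\label{ric}\\
|M|_{g_{t}}&\geq A^{-1}.\label{vol}
\end{align}

The usual extension criteria involve an upper curvature bound. \v{S}e\v{s}um \cite{Se} showed that a bound for $|Rc|$ suffices, and B.~Wang \cite{W1} that \eqref{ric} suffices together with a spacetime $L^{(n+2)/2}$ bound for $R$. Four-dimensional flows with bounded scalar curvature were shown to converge to orbifolds by Bamler--Zhang \cite{BZ} and Simon \cite{Si}. According to the recent preprints \cite{O1,O2}, flows with bounded scalar curvature extend smoothly in dimension four but need not do so in high dimensions. These results do not apply under \eqref{ric},\eqref{vol}, where the upper bound for $R$ is exactly what is missing.

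Z.~Zhang \cite{Z} ruled out singularities under \eqref{ric},\eqref{vol} for K\"ahler flows. X.~Chen and F.~Yuan \cite{CY} did so in dimension three, and posed the question in general. The closest work to ours is that of Hallgren \cite{H}. He proved that all tangent flows are Ricci-flat cones, and that for simply connected $M^{4}$ the flow converges to a $C^{0}$ orbifold with finitely many singular points. Whether singular points actually occur remained open for every $n\geq4$. We show that they do not.

\begin{thm}\label{thm1}
A closed Ricci flow satisfying \eqref{ric},\eqref{vol} has $\sup_{M\times[0,T)}|Rm|<\infty$, and so extends smoothly past time $T$.
\end{thm}

Thus under \eqref{ric} alone, a singularity forces the volume to tend to zero. The next theorem gives the rate, and shows that the singularity occupies all of $M$.

\begin{thm}\label{thm2}
Suppose a closed Ricci flow satisfies \eqref{ric} and is singular at time $T$. Then there are $c,C>0$, depending on the flow, such that for all $t$ close to $T$,
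\[
\min_{M}R(\cdot,t)\geq\frac{c}{T-t},\qquad|M|_{g_{t}}\leq C(T-t).
\]
\end{thm}

Both rates are attained by the product of a round $\mathbb{S}^{2}$ with a flat torus. The first inequality immediately gives $|M|_{g_{t}}\leq C(T-t)^{c}$. To reach the exponent one, we use a recent volume estimate of Antonelli \cite{An} and Koirala \cite{K}.

We deduce Theorem \ref{thm1} from a pointwise criterion in which the Ricci curvature may tend to $-\infty$ at the Type-I rate.

\begin{thm}\label{thm3}
For every $v>0$ there exists $\epsilon=\epsilon(n,v)>0$ with the following property. Let $(M^{n},(g_{t})_{t\in[0,T)})$ be a closed Ricci flow and $x\in M$. Suppose that for all $t$ close to $T$,
\[
Rc(g_{t})\geq-\frac{\epsilon}{T-t}g_{t},\qquad|B(x,t,r)|_{g_{t}}\geq vr^{n}\quad\text{for }0<r\leq\epsilon^{-1/2}\sqrt{T-t}.
\]
Then $|Rm|$ is bounded on $U\times[0,T)$ for some neighborhood $U$ of $x$.
\end{thm}

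The Ricci hypothesis is optimal up to the value of $\epsilon$. Indeed, M\'aximo's singularities \cite{M} are of Type I and are modeled on a shrinker with Euclidean volume growth \cite{FIK}. They therefore satisfy $Rc\geq-C/(T-t)$, as well as the volume hypothesis for a fixed $v$ and every $\epsilon$.

The upper curvature bound comes from the following estimate. It says that small scalar curvature at one point controls the Ricci curvature on a whole ball at an earlier time, however large $|Rm|$ may be there.

\begin{thm}\label{thm4}
For $v>0$, $K\geq1$ and $\eta\in(0,1)$, there exists $\delta=\delta(n,v,K,\eta)\in(0,1)$ with the following property. Let $(M^{n},(g_{t})_{t\in[-2,1]})$ be a closed Ricci flow with $Rc\geq-\delta g$, and suppose $|B(x,t,1)|_{g_{t}}\geq v$ for all $t\in[-1,1]$. If $R(y,1)\leq\delta$ for some $y\in B(x,1,K)$, then $|Rc|(\cdot,0)\leq\eta$ on $B(x,0,K)$.
\end{thm}

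\begin{rem}
Our proof of Theorem \ref{thm4} needs the time interval $[0,1]$, and gives no scale-invariant bound on the final time slice. In particular, we do not settle the conjecture of Deng--Wang--Zhang \cite[Conjecture 1.6]{DWZ} on ancient flows with $Rc\geq0$.
\end{rem}

The paper is organized as follows.

In Section 2, we recall results of Perelman, Bamler and Cheeger--Colding, and show that lower bounds for supersolutions of the heat equation spread forwards in time.

In Section 3, we show that noncollapsed flows whose scalar curvature tends to zero in $L^{1}$ converge to static Ricci-flat spaces with singular set of codimension at least three.

In Section 4, we prove a Liouville theorem on these spaces: a nonzero nonnegative tensor satisfying the Lichnerowicz heat equation and the contracted Bianchi identity cannot decay like $1/t$. On a cone, the Bianchi identity gives a monotonicity formula like Price's formula for stationary harmonic maps \cite{Pr}. In the equality case the tensor must concentrate on the singular set, which is too small to carry the resulting measure. This step follows the pattern of Lin's analysis of defect measures \cite{Li}. Normalized scalar curvature measures and a divergence identity also appear, for a different problem, in \cite{Y}.

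In Section 5, we prove Theorem \ref{thm4}. If it failed, then after a point of large curvature the scalar curvature would decay at least like $1/t$ over many scales. Dividing $Rc$ by its size and passing to a limit would contradict the Liouville theorem.

In Section 6, we prove Theorems \ref{thm3} and \ref{thm1}. Volume comparison and the self-similarity of tangent flows supply the points of small scalar curvature needed in Theorem \ref{thm4}. The metric near $x$ then changes too slowly for a singularity to form, as in Wang's gap theorem \cite{W2}.

In Section 7, we prove Theorem \ref{thm2}.

\section{Preliminaries}

All flows are closed and $n$-dimensional, and all constants may depend on $n$. We write $d_{t}$ and $B(x,t,r)$ for the distance and the balls of $g_{t}$, $\omega_{n}$ for the volume of the Euclidean unit ball, and $\Box=\partial_{t}-\Delta$. The curvature scale
\[
\rr(x,t):=\sup\{r>0;\ |Rm|(\cdot,t)\leq r^{-2}\text{ on }B(x,t,r)\}
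\]
is $1$-Lipschitz in $x$. If $Rc\geq-Ag$ on $[s,t]$, then
\begin{equation}\label{mono}
d_{t}\leq e^{A(t-s)}d_{s},\qquad dg_{t}\leq e^{nA(t-s)}dg_{s}.
\end{equation}
If $|Rc|\leq Cr^{-2}$ on $B(z,t,r)$, then by \cite[Lemma 8.3]{P}, in the barrier sense,
\begin{equation}\label{dist}
\Box d_{t}(z,\cdot)\geq-C'r^{-1}\quad\text{outside }B(z,t,r).
\end{equation}

Let $\nu_{x,t;s}$ be the conjugate heat kernel measure based at $(x,t)$, and $d_{W_{1}}^{g_{s}}$ the Wasserstein distance of $g_{s}$. The distance between two conjugate heat flows is nondecreasing in $s$ \cite[Lemma 2.7]{B1}. In particular, $d_{W_{1}}^{g_{s}}(\nu_{x,t;s},\nu_{y,t;s})\leq d_{t}(x,y)$.

We use the following facts about noncollapsed Ricci limit spaces \cite{Co,CC0,CC}. Volumes converge to $\cH^{n}$. The regular set $\cR$, where the volume density is one, is dense; its complement is denoted by $\cS$. Tangent cones are metric cones, and so are tangent cones at infinity when the lower Ricci bounds tend to zero and the volume growth is Euclidean.

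\begin{thm}[Forwards and backwards pseudolocality; {\cite{P,Lu}, \cite[Theorem 2.47]{B3}}]\label{pseudo}
For $v>0$ there is $\epsilon_{P}(v)\in(0,1)$ such that the following holds for a flow defined on $I\supseteq[t-r^{2},t]$. If $\rr(x,t)\geq r$ and $|B(x,t,r)|_{g_{t}}\geq vr^{n}$, then $|Rm|\leq(\epsilon_{P}r)^{-2}$ on $B(x,t,\epsilon_{P}r)\times\{s\in I;\ |s-t|\leq(\epsilon_{P}r)^{2}\}$.
\end{thm}

\begin{thm}[{\cite[Theorem 2.28]{B3}}]\label{integral}
Suppose a flow is defined on $[t_{0}-2r^{2},t_{0}+r^{2}]$ and its pointed Nash entropy satisfies $\mathcal{N}_{x,t_{0}}(r^{2})\geq-Y$. Let $P^{*}(x,t_{0};r)$ be the set of $(y,t)$ with $|t-t_{0}|\leq r^{2}$ and $d_{W_{1}}^{g_{s}}(\nu_{x,t_{0};s},\nu_{y,t;s})<r$, where $s=t_{0}-r^{2}$. Then
\[
\iint_{P^{*}(x,t_{0};r)}\rr^{-3}\,dg_{t}\,dt\leq C(Y)r^{n-1}.
\]
\end{thm}

Bamler proves this for every exponent below four and for the parabolic curvature scale, which is at most $\rr$. By \cite[Theorem 8.1]{B1}, the entropy bound holds with $Y=Y(v)$ if $R\geq-nr^{-2}$ and $|B(x,t_{0},r)|_{g_{t_{0}}}\geq vr^{n}$.

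\begin{defn}
A flow is \emph{$(v,r)$-controlled at $x$ on $[t_{0},t_{1}]$} if it is defined on $[t_{0}-r^{2},t_{1}]$, and if $Rc(g_{t})\geq-r^{-2}g_{t}$ and $|B(x,t,r)|_{g_{t}}\geq vr^{n}$ for all $t\in[t_{0},t_{1}]$.
\end{defn}

By volume comparison, such a flow is $(cv,r')$-controlled at $x$ for all $r'\leq r$. If $t_{1}-t_{0}\leq Kr^{2}$, then by \eqref{mono} it is also $(c(K)v,r)$-controlled at every $y$ with $d_{t_{0}}(x,y)\leq Kr$. We use both facts without further mention.

Part $(i)$ of the next lemma is the Chen--Yuan version of Anderson's $\epsilon$-regularity theorem \cite{A,CY}; see \cite[Section 2]{H}. We recall the proof because our hypotheses concern only one time slice.

\begin{lem}\label{reg}
$(i)$ There is $\delta_{0}\in(0,1)$ such that, if a flow is defined on $[t-r^{2},t]$, $Rc(g_{t})\geq-\delta_{0}r^{-2}g_{t}$, and $|B(x,t,r)|_{g_{t}}\geq(1-\delta_{0})\omega_{n}r^{n}$, then $\rr(x,t)\geq\delta_{0}r$.

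$(ii)$ There is $\sigma=\sigma(v)\in(0,\frac14)$ such that, if a flow is $(v,r)$-controlled at $x$ on $[t_{0},t_{1}]$, then some $z\in B(x,t_{0},r/2)$ satisfies $\rr(z,t)\geq\sigma r$ for $t_{0}\leq t\leq\min\{t_{1},t_{0}+\sigma^{2}r^{2}\}$.
\end{lem}

\begin{proof}
$(i)$ Take $r=1$, and suppose there are counterexamples $x_{i}$ with constants $\delta_{i}\to0$. By volume comparison, balls of radius at most one centered in $B_{i}:=B(x_{i},t,\sqrt{\delta_{i}})$ have volume ratio tending to one. Choose $y_{i}\in B_{i}$ minimizing $\rr/d_{t}(\cdot,\partial B_{i})$, and rescale so that $\rr(y_{i},t)=1$. Then $\rr\geq\frac12$ on balls around $y_{i}$ whose radii tend to infinity. By Theorem \ref{pseudo} and Shi's estimates, the time slices subconverge smoothly to a complete manifold with $Rc\geq0$ and volume ratio one. This is $\mathbb{R}^{n}$, contradicting $\rr(y_{i},t)=1$.

$(ii)$ By Gromov compactness, density of $\cR$ and volume convergence, there is a ball $B(z,t_{0},r')$ with $z\in B(x,t_{0},r/2)$ and $r'\geq c(v)r$ to which $(i)$ applies. Now use Theorem \ref{pseudo}.
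\end{proof}

\begin{lem}\label{drift}
Suppose a flow is $(v,r)$-controlled at $x$ on $[t_{0},t_{1}]$, where $\tau:=t_{1}-t_{0}\leq r^{2}$.

$(i)$ $d_{W_{1}}^{g_{t_{0}}}(\nu_{x,t_{1};t_{0}},\delta_{x})\leq C(v)\sqrt{\tau}$.

$(ii)$ If $d_{t_{1}}(x,y)\leq Kr$ and $\tau\leq c(v,K)r^{2}$, then $d_{t_{0}}(x,y)\leq d_{t_{1}}(x,y)+C(v,K)\sqrt{\tau}$.
\end{lem}

\begin{proof}
$(i)$ We may assume $\tau=r=1$. On a subinterval $[a,b]$ of length at most $\sigma^{2}$, take $z$ from Lemma \ref{reg}$(ii)$. Let $f=\chi(d_{t}(z,\cdot))$, where $\chi$ is smooth, nondecreasing, constant on $[0,\sigma]$, and satisfies $\chi(s)\geq s$ with equality for $s\geq1$. By \eqref{dist}, $\Box f\geq-C$, so $\int f\,d\nu_{z,b;a}\leq f(z,b)+C\leq C$. Hence
\[
d_{W_{1}}^{g_{t_{0}}}(\nu_{x,b;t_{0}},\nu_{x,a;t_{0}})\leq d_{W_{1}}^{g_{a}}(\nu_{x,b;a},\delta_{x})\leq d_{b}(x,z)+C+d_{a}(x,z)\leq C.
\]
Sum over a bounded number of subintervals.

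$(ii)$ If $d_{t_{0}}(x,y)\leq(K+1)r$, apply $(i)$ at $x$ and at $y$ and use the triangle inequality. Otherwise a $g_{t_{1}}$-minimizing geodesic from $x$ to $y$ contains a point $y'$ with $d_{t_{0}}(x,y')=(K+1)r$. For small $c$, this contradicts the first case applied to $y'$.
\end{proof}

\begin{lem}\label{spread}
Suppose a flow is $(v,r)$-controlled at $x$ on $[t_{0},t_{1}]$, where $K^{-1}r^{2}\leq t_{1}-t_{0}\leq Kr^{2}$. If $u\geq0$ and $\Box u\geq0$, then
\[
\inf_{B(x,t_{1},Kr)}u(\cdot,t_{1})\geq c(v,K)\inf_{B(x,t_{0},r)}u(\cdot,t_{0}).
\]
\end{lem}

\begin{proof}
Take $r=1$. After subdividing, we may assume $c(v,K)\leq t_{1}-t_{0}\leq\sigma^{2}$. Take $z$ from Lemma \ref{reg}$(ii)$, and let $\ell(t)$ increase linearly from $\sigma$ to $2K+2$. Let $\chi$ be a nonincreasing $C^{2}$ function equal to $1$ for $s\leq0$ and to $(1-s)_{+}^{3}$ for $s\geq\frac12$. By \eqref{dist}, $\Phi:=\chi((d_{t}(z,\cdot)-\sigma)/\ell(t))$ satisfies
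\[
\Box\Phi\leq C|\chi'|-\ell^{-2}\chi''\leq\Lambda\Phi
\]
in the barrier sense, with $\Lambda=\Lambda(v,K)$. At time $t_{0}$ it is supported in $B(x,t_{0},1)$, and at time $t_{1}$ it is at least $\frac18$ on $B(x,t_{1},K)$. Compare $u$ with a multiple of $e^{-\Lambda(t-t_{0})}\Phi$.
\end{proof}

Suppose the regular set of a metric cone with vertex $o$ is a smooth Riemannian manifold. There the dilations are smooth homotheties generated by $V=\frac12\nabla d^{2}(o,\cdot)$, so $\nabla V=\mathrm{Id}$. The next lemma is a linear form of Claim 3 in the proof of \cite[Theorem 1.1]{H}; compare \cite[Section 12.1]{P}. We write $\Delta_{L}$ for the Lichnerowicz Laplacian.

\begin{lem}\label{cone}
Let $(U,g)$ carry a vector field with $\nabla V=\mathrm{Id}$. Let $(h_{t})_{t\in(-\tau,0]}$ be a smooth family of nonnegative symmetric $2$-tensors with $\partial_{t}h=\Delta_{L}h$ at $t=0$. If $h_{0}(V,V)\equiv0$, then $h_{0}\equiv0$.
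\end{lem}

\begin{proof}
Nonnegativity gives $h_{0}(V,\cdot)=0$, and taking the divergence gives $\dv h_{0}(V)=-\tr h_{0}$. Hence
\[
0=\Delta(h_{0}(V,V))=(\Delta h_{0})(V,V)+4\dv h_{0}(V)+2\tr h_{0}=(\Delta h_{0})(V,V)-2\tr h_{0}.
\]
Since $Rm(\cdot,\cdot)V=0$, we also have $(\Delta h_{0})(V,V)=\partial_{t}|_{t=0}h_{t}(V,V)\leq0$. Thus $\tr h_{0}\leq0$.
\end{proof}

\section{Limits of Almost Static Flows}

\begin{defn}
A sequence of pointed flows $(M_{i},g_{t}^{i},x_{i})$ is \emph{noncollapsed} if there is $v>0$ such that, for each $D\geq1$ and all large $i$, the $i$-th flow is $(v,D)$-controlled at $x_{i}$ on $[-D^{2},D^{2}]$. It is \emph{almost static} if in addition, for each $D$,
\[
\lim_{i\to\infty}\int_{-D}^{D}\int_{B(x_{i},t,D)}|R|\,dg_{t}^{i}\,dt=0.
\]
A \emph{static limit} is a pointed Gromov--Hausdorff limit $(X,d,x)$ of the slices $(M_{i},g_{0}^{i},x_{i})$ of an almost static sequence.
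\end{defn}

Along a noncollapsed sequence, $Rc\geq-o(1)$ on compact time intervals.

\begin{lem}\label{L3}
For a noncollapsed sequence and each $D$,
\[
\limsup_{i\to\infty}\int_{-D}^{D}\int_{B(x_{i},t,D)}\rr^{-3}\,dg_{t}^{i}\,dt<\infty.
\]
\end{lem}

\begin{proof}
Let $|t_{0}|\leq D$, $t\in[t_{0},t_{0}+1]$ and $y\in B(x_{i},t,D)$. Lemma \ref{drift}$(i)$ gives $d_{W_{1}}(\nu_{y,t;t_{0}},\delta_{x_{i}})\leq D+C$, so $(y,t)\in P^{*}(x_{i},t_{0};D+C+1)$. Apply Theorem \ref{integral} for finitely many $t_{0}$.
\end{proof}

\begin{prop}\label{static}
Let $(X,d,x)$ be a static limit.

$(i)$ For $y\in X$ and $r>0$, we have $vr^{n}\leq\cH^{n}(B(y,r))\leq\omega_{n}r^{n}$. If $y_{i}\to y$, then for large $i$ the flows are $(v/2,r)$-controlled at $y_{i}$ on any given compact interval.

$(ii)$ $\cR$ is open and is a smooth Ricci-flat manifold $(\cR,g)$. After passing to a subsequence, there are time-independent embeddings $\psi_{i}$ of an exhaustion of $\cR$ into $M_{i}$, compatible with the Gromov--Hausdorff convergence, such that $\psi_{i}^{*}g_{t}^{i}\to g$ in $C_{loc}^{\infty}(\cR\times\mathbb{R})$. Every ball $B(y,r)$ contains a ball of radius $c(v)r$ lying in $\cR$.

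$(iii)$ $\cS$ has Hausdorff dimension at most $n-3$.

$(iv)$ If $y\in X$ and $r_{j}\to0$ or $r_{j}\to\infty$, then $(X,r_{j}^{-1}d,y)$ subconverges to a metric cone which is a static limit. The convergence is smooth on its regular set.
\end{prop}

\begin{proof}
We first show that all time slices converge to $X$, by the same Gromov--Hausdorff approximations and locally uniformly in time. Fix $D\geq1$ and put $\Omega:=B(x_{i},-D,2D)$. By \eqref{mono}, $\Omega\subseteq B(x_{i},t,3D)$ for $|t|\leq D$ and large $i$. Since $Rc\leq(|R|+o(1))g$, for almost every $t$ we have
\[
-\partial_{t}d_{t}(y,y')\leq\int_{\gamma}(|R|+o(1))
\]
along any $g_{t}^{i}$-minimizing geodesic $\gamma$ from $y$ to $y'$. The segment inequality \cite[Theorem 2.11]{CC0} and the bound $dg_{D}^{i}\leq2\,dg_{t}^{i}$ give
\[
\int_{\Omega\times\Omega}(d_{-D}-d_{D})_{+}\,dg_{D}^{i}\,dg_{D}^{i}\leq C(D)\int_{-D}^{D}\int_{B(x_{i},t,6D)}(|R|+o(1))\,dg_{t}^{i}\,dt\to0.
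\]
The volume of any subset of $\Omega$ changes by $o(1)$ during $[-D,D]$. So $g_{-D}^{i}$-balls of fixed radius in $\Omega$ have $g_{D}^{i}$-volume bounded below, and the pairs for which $d_{-D}-d_{D}\leq o(1)$ are $o(1)$-dense in $\Omega\times\Omega$. By \eqref{mono}, it follows that $d_{t}-d_{-D}\to0$ uniformly on $\overline{\Omega}\times\overline{\Omega}\times[-D,D]$. A path leaving $\Omega$ must cross $\partial\Omega$, so also $B(x_{i},t,D)\subseteq\Omega$ for large $i$. This proves the assertion.

$(i)$ This now follows from volume convergence and volume comparison.

$(ii)$ Let $z_{i}\to z\in\cR$. By volume convergence, Lemma \ref{reg}$(i)$ applies to $B(z_{i},t,r)$ for some $r>0$, all $|t|\leq D$ and large $i$. By Shi's estimates, the flows subconverge smoothly near $\{z\}\times\mathbb{R}$. The limit has $Rc\geq0$ and $R=0$, so it is Ricci-flat and constant in time. Conversely, if $z_{i}\to z$ and $\rr(z_{i},t_{i})\not\to0$ for some bounded sequence $t_{i}$, then $z\in\cR$. The last statement thus follows from $(i)$ and Lemma \ref{reg}$(ii)$.

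$(iii)$ By the converse just noted and the Lipschitz property of $\rr$, if $y_{i}\to y$ and $d(y,\cS)<s$, then $\rr(y_{i},t)<2s$ for all $t\in[0,1]$ and large $i$. Lemma \ref{L3} gives $\cH^{n}(\{d(\cdot,\cS)<s\}\cap B(x,D))\leq C(D)s^{3}$. Combine this with $(i)$.

$(iv)$ The limit is a metric cone, and it is a static limit by $(i)$ and a diagonal argument. Lemma \ref{reg}$(i)$ passes to $X$: a ball $B(z,r)$ of volume greater than $(1-\delta_{0})\omega_{n}r^{n}$ has $B(z,\delta_{0}r)\subseteq\cR$, with $|Rm|\leq(\delta_{0}r)^{-2}$ there. Volume convergence and elliptic regularity give the smooth convergence.
\end{proof}

From now on, integrals over $X$ are taken with respect to $\cH^{n}$.

\begin{prop}\label{heat}
The heat kernel of a static limit satisfies
\[
C^{-1}\tau^{-n/2}e^{-Cd^{2}(y,z)/\tau}\leq p_{\tau}(y,z)\leq C\tau^{-n/2}e^{-d^{2}(y,z)/(C\tau)},\qquad C=C(v).
\]
Every nonnegative solution $u$ of the heat equation on $\cR\times\mathbb{R}$ satisfies $u(y,t+\tau)\geq\int p_{\tau}(y,\cdot)u(\cdot,t)$.
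\end{prop}

\begin{proof}
The space $X$ is doubling and satisfies a Poincar\'e inequality at all scales \cite{CC}, so the Gaussian bounds follow from \cite{St} and Proposition \ref{static}$(i)$. Since $\cH^{n-2}(\cS)=0$ and $\cH^{n}(B(y,r))\leq\omega_{n}r^{n}$, the set $\cS$ has zero capacity. Thus $C_{c}^{\infty}(\cR)$ is dense in $W^{1,2}(X)$, and $p$ restricts to the minimal heat kernel of $\cR$. This gives the last statement.
\end{proof}

\section{A Liouville Theorem for Linearized Ricci Tensors}

Let $X$ be a static limit. A smooth family $h$ of symmetric $2$-tensors on $\cR\times\mathbb{R}$ is \emph{admissible} if
\[
h\geq0,\qquad\partial_{t}h=\Delta_{L}h,\qquad\dv h=\tfrac12du,\qquad\text{where }u:=\tr h.
\]
Nothing is assumed about $h$ near $\cS$. Note that $|h|\leq u$ and $\Box u=0$. Infima of $u$ are taken over regular points.

\begin{thm}\label{liouville}
If $h$ is admissible and $\inf_{B(x,r)}u(\cdot,r^{2})\leq Cr^{-2}$ for all $r\geq1$, then $h\equiv0$.
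\end{thm}

We measure the size of $h$ by
\[
m(y,r):=\sup_{|t|\leq r^{2}}r^{-n}\int_{B(y,r)}u(\cdot,t).
\]
By Proposition \ref{heat},
\begin{equation}\label{harnack}
m(y,r)\leq C(v)\inf_{B(y,2r)}u(\cdot,4r^{2})<\infty.
\end{equation}

\begin{lem}\label{blow}
Let $h$ be admissible, $y\in X$, $\gamma>0$, and let $r_{j}\to0$ or $r_{j}\to\infty$. Suppose that $m(y,r_{j})>0$, and that $m(y,\lambda r_{j})\leq2\lambda^{-\gamma}m(y,r_{j})$ for each $\lambda\geq1$ and all large $j$. Then some static limit which is a cone with vertex $o$ carries a nonzero admissible tensor with $m(o,r)\leq2r^{-\gamma}$ for all $r\geq1$.
\end{lem}

\begin{proof}
Rescale parabolically so that $r_{j}$ becomes $1$, and multiply $h$ by a constant so that $m(y,1)=1$. Let $Y$ be a limit cone as in Proposition \ref{static}$(iv)$. The traces $u_{j}$ are locally bounded in $L^{1}$. Interior parabolic estimates bound $u_{j}$, and then $h_{j}$ with all its derivatives, on compact subsets of $\cR(Y)\times\mathbb{R}$. A subsequential limit is admissible, and satisfies the bound by Fatou's lemma. It is nonzero because \eqref{harnack} gives $u_{j}(\cdot,4)\geq c$ on $B(y,2)\cap\cR$.
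\end{proof}

Fix a smooth function $\phi$ with $\phi=1$ on $[0,\frac12]$, $\phi'<0$ on $(\frac12,1)$, and $\phi=0$ on $[1,\infty)$.

\begin{lem}[Monotonicity]\label{monotone}
Suppose the static limit $X$ is a cone with vertex $o$, and $h$ is admissible. Put $b:=d(o,\cdot)$ and $Q(r,t):=r^{2-n}\int\phi(b/r)\,u(\cdot,t)$. For almost every $t$ and all $r>0$,
\begin{equation}\label{Q}
r\partial_{r}Q(r,t)=2r^{2-n}\int\frac{b}{r}\,|\phi'(b/r)|\,h(\nabla b,\nabla b)\geq0.
\end{equation}
\end{lem}

\begin{proof}
We first construct cutoff functions. Fix $D\in\mathbb{N}$. By Proposition \ref{heat}, the Green's function $G=\int_{0}^{\infty}p_{\tau}\,d\tau$ is comparable to $d^{2-n}$. For each $j$, cover $\cS\cap\overline{B}(o,2D)$ by finitely many balls $B(y_{k},s_{k})$ with $y_{k}\in\cS$ and $\sum s_{k}^{n-2}\leq1/j$. For a suitable $C(v)$, the function
\[
f_{j}:=C(v)\sum_{k}s_{k}^{n-2}G(y_{k},\cdot)
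\]
is at least $1$ on these balls. It is nonnegative and harmonic on $\cR$, and tends to zero in $C_{loc}^{\infty}(\cR)$. Thus $\eta_{j}:=(1-f_{j})_{+}^{4}$ vanishes near $\cS\cap\overline{B}(o,2D)$, tends to $1$ in $C_{loc}^{1}(\cR)$, and satisfies
\[
\Delta\eta_{j}=12(1-f_{j})_{+}^{2}|\nabla f_{j}|^{2}\geq\tfrac34|\nabla\eta_{j}|^{2}.
\]
Let $\zeta:=\phi(b/2D)$. Since $\Delta b^{2}=2n$, both $\nabla\zeta$ and $\Delta\zeta^{2}$ are bounded. Young's inequality gives
\[
\frac{d}{dt}\int u\zeta^{2}\eta_{j}=\int u\,\Delta(\zeta^{2}\eta_{j})\geq\frac12\int u\zeta^{2}|\nabla\eta_{j}|^{2}-C\int_{B(o,2D)}u.
\]
By \eqref{harnack}, $\int_{-D}^{D}\int_{B(o,D)}u|\nabla\eta_{j}|^{2}$ is therefore bounded independently of $j$. For every compact $F\subseteq\cR$, Cauchy--Schwarz gives
\[
\limsup_{j\to\infty}\int_{-D}^{D}\int_{B(o,D)}u|\nabla\eta_{j}|\leq C\Big(\int_{-D}^{D}\int_{B(o,D)\setminus F}u\Big)^{1/2},
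\]
and the right side can be made arbitrarily small. Along a subsequence, we conclude that $\int_{B(o,D)}u|\nabla\eta_{j}|\to0$ for almost every $t\in[-D,D]$.

Fix such a $t$ and $r\leq D$. Pair the divergence-free tensor $ug-2h$ with the covariant derivative of $\eta_{j}\phi(b/r)V$, where $V=b\nabla b$, and integrate. The term containing $\nabla\eta_{j}$ tends to zero. Since $\nabla V=\mathrm{Id}$, we obtain
\[
\int\Big((n-2)\phi(b/r)u+\frac{b}{r}\phi'(b/r)\big(u-2h(\nabla b,\nabla b)\big)\Big)=0.
\]
This is \eqref{Q}.
\end{proof}

\begin{lem}\label{morrey}
If $h$ is admissible on a static limit $X$, then $\sup_{r\leq1}r^{5/2}m(y,r)<\infty$ for every $y\in X$.
\end{lem}

\begin{proof}
Otherwise there are $r_{j}\to0$ with $r_{j}^{5/2}m(y,r_{j})\geq\frac12\sup_{r\in[r_{j},1]}r^{5/2}m(y,r)>0$. Lemma \ref{blow} gives a nonzero admissible tensor on a cone with $m(o,r)\leq2r^{-5/2}$ for $r\geq1$. For this tensor, $Q(r,t)\to0$ as $r\to\infty$ for each $t$. By Lemma \ref{monotone}, $Q(\cdot,t)\equiv0$ for almost every $t$, so the tensor vanishes. This is a contradiction.
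\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Suppose $h\not\equiv0$. By \eqref{harnack}, $r^{2}m(x,r)$ is bounded for $r\geq1$, and it is positive for large $r$. Choose $r_{j}\geq j$ with $r_{j}^{2}m(x,r_{j})\geq\frac12\sup_{r\geq j}r^{2}m(x,r)$. By Lemma \ref{blow}, we may assume that $X$ is a cone and that $m(o,r)\leq Cr^{-2}$ for $r\geq1$. After translating time and enlarging $C$, we may also assume that $u(\cdot,0)\not\equiv0$ and that \eqref{Q} holds at $t=0$. Then $Q(r,0)$ increases to some $q\in(0,\infty)$ as $r\to\infty$.

Let $h_{j}(t)$ be the pullback of $h(j^{2}t)$ by the dilation with factor $j$. It is admissible, and the associated quantities satisfy
\[
m_{j}(o,r)\leq Cr^{-2}\quad(r\geq1),\qquad Q_{j}(r,0)=Q(jr,0)\to q\quad(r>0).
\]
Along a subsequence, $h_{j}$ converges smoothly on $\cR\times\mathbb{R}$ to an admissible $h_{\infty}$, and the measures $\mu_{j}:=u_{j}(\cdot,0)\cH^{n}$ converge weakly to a Radon measure $\mu$ with $\int\phi(b)\,d\mu=q>0$.

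Integrate \eqref{Q} for $h_{j}$ between two fixed radii and let $j\to\infty$. Fatou's lemma gives $h_{\infty}(V,V)\equiv0$ at $t=0$. By Lemma \ref{cone}, $h_{\infty}$ vanishes at $t=0$. Hence $\mu$ is supported in $\cS$.

Let $y\in\cS$ and $r\leq1$. Proposition \ref{heat} gives $\mu_{j}(B(y,r))\leq Cr^{n}u_{j}(z,r^{2})$ for all $z\in B(y,r)\cap\cR$. Let $j\to\infty$, average over $z$, and apply Lemma \ref{morrey} to $h_{\infty}$:
\[
\mu(B(y,r))\leq Cr^{n}m_{\infty}(y,r)\leq C_{y}r^{n-5/2}.
\]
Since $\cH^{n-5/2}(\cS)=0$, a covering argument shows that, for each $k$, the set of $y\in\cS$ with $C_{y}\leq k$ is $\mu$-null. Thus $\mu=0$, a contradiction.
\end{proof}

\begin{rem}
The bound on $\cS$ is essential. On a flat cone with a codimension two edge, let $u=0$ for $t\leq0$ and $u=t^{-1}e^{-d^{2}(\cdot,\cS)/4t}$ for $t>0$. Let $h$ be $u/2$ times the metric of the two-dimensional factor. This tensor satisfies the equations on $\cR\times\mathbb{R}$ and decays like $1/t$.
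\end{rem}

\section{$\epsilon$-Regularity for the Ricci Curvature}

If $Rc\geq-Ag$ with $A>0$, then $u:=R+2nA$ satisfies
\begin{equation}\label{u}
u\geq nA,\qquad|Rc|\leq u,\qquad0\leq\Box u=2|Rc|^{2}\leq2u^{2}.
\end{equation}
We first pass from the value of $u$ at a point to a lower bound on a ball.

\begin{lem}\label{fat}
Suppose $u(y,s)=H\leq\lambda^{-2}$, and $u(\cdot,t)\leq4H$ on $B(y,t,\lambda)$ for all $t\in[s-\lambda^{2},s]$. Then $u(\cdot,s)\geq H/4$ on $B(y,s,c\lambda)$, where $c=c(n)\in(0,1)$.
\end{lem}

\begin{proof}
Take $\lambda=1$, and let $\tau\in(0,1)$. Let $w$ solve the heat equation on $M\times[s-\tau,s]$ with initial value $\min\{u,4H\}$. Then $0\leq w\leq u$. Under Ricci flow $\Box|\nabla w|^{2}\leq0$, so the maximum principle for $(t-s+\tau)|\nabla w|^{2}+\frac12w^{2}$ gives $|\nabla w|(\cdot,s)\leq4H\tau^{-1/2}$.

By \eqref{dist} and \eqref{u}, $\Phi:=1-\phi(d_{t}(y,\cdot))$ satisfies $\Box\Phi\geq-C$. On the region $\{d_{t}(y,\cdot)\leq1\}$ we have $\Box(u-w)\leq32H$. The maximum principle on this region gives
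\[
u-w\leq4H\Phi+CH(t-s+\tau).
\]
For small $\tau=\tau(n)$ we get $w(y,s)\geq H/2$, and the gradient bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Suppose there are counterexamples $(M_{i},g_{t}^{i},x_{i})$ with $\delta_{i}\to0$. Put $u:=R+2n\delta_{i}$, so that $u(\cdot,0)>\eta$ somewhere in $B(x_{i},0,K)$. Constants may depend on $v,K,\eta$, but not on $i$.

\claim{Step 1} Choice of a basepoint.

On the compact set where $t\in[-\frac14,0]$ and $d_{t}(x_{i},y)\leq K+1$, define
\[
\omega(y,t):=\min\big\{K+1-d_{t}(x_{i},y),\ (t+\tfrac14)^{1/2}\big\}.
\]
Let $(y_{i},s_{i})$ maximize $\omega^{2}u$, and let $\omega_{*}\leq\frac12$ and $H$ be the values of $\omega$ and $u$ there. Then $\omega_{*}^{2}H\geq\eta/4$. By Lemma \ref{drift}$(ii)$, there is $r_{0}\in(0,\frac12]$ such that
\begin{equation}\label{back}
d_{t}(x_{i},y_{i})\leq d_{s_{i}}(x_{i},y_{i})+C\sqrt{s_{i}-t}\qquad\text{for }t\in[s_{i}-r_{0}^{2},s_{i}].
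\end{equation}
In particular, $d_{t}(x_{i},y_{i})\leq C$ on $[s_{i}-r_{0}^{2},1]$, and the flow is $(v',1)$-controlled at $y_{i}$ on this interval for some $v'>0$.

Put $\lambda:=a\sqrt{\eta/H}\leq2a\omega_{*}$, where $a\leq r_{0}$ is a small constant. By \eqref{back}, $\omega\geq\omega_{*}/2$, and hence $u\leq4H$, on $B(y_{i},t,\lambda)$ for $t\in[s_{i}-\lambda^{2},s_{i}]$. Define the continuous, scale-invariant function
\[
I_{i}(r):=r^{2}\inf_{B(y_{i},s_{i}+r^{2},r)}u(\cdot,s_{i}+r^{2}),\qquad0<r\leq r_{0}.
\]
Since $H\lambda^{2}=a^{2}\eta$, Lemmas \ref{fat} and \ref{spread} give $I_{i}(c\lambda)\geq c'>0$.

\claim{Step 2} Choice of a scale.

For fixed $\theta>0$ and $r\in[\theta,r_{0}]$, Lemma \ref{spread} on $[s_{i}+r^{2},1]$ gives
\[
I_{i}(r)\leq C(\theta)\inf_{B(x_{i},1,K)}u(\cdot,1)\leq C(\theta)\delta_{i}.
\]
Choose $\theta_{i}\to0$ so slowly that $e_{i}:=2\max_{[\theta_{i},r_{0}]}I_{i}\to0$. By Step 1, for large $i$ there is a largest $r_{i}\leq r_{0}$ with $I_{i}(r_{i})\geq e_{i}$. It satisfies $r_{i}<\theta_{i}$ and $I_{i}(r_{i})=e_{i}$.

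Translate $s_{i}$ to $0$ and rescale $r_{i}$ to $1$, keeping the same notation. We obtain a noncollapsed sequence based at $y_{i}$, with $Rc\geq-A_{i}g$ and $u=R+2nA_{i}$, where $A_{i}=\delta_{i}r_{i}^{2}$. Moreover,
\begin{equation}\label{I}
I_{i}(1)=e_{i},\qquad I_{i}(r)\leq e_{i}\quad\text{for }1\leq r\leq r_{0}/r_{i}.
\end{equation}
Since $I_{i}(r)\geq nA_{i}r^{2}$ and $r_{0}/r_{i}\to\infty$, we have $A_{i}/e_{i}\to0$.

\claim{Step 3} The sequence is almost static.

Suppose $|t|\leq D$, $z\in B(y_{i},t,D)$ and $\rr(z,t)\geq\rho$. By Theorem \ref{pseudo}, the flow has bounded geometry on a two-sided parabolic neighborhood of $(z,t)$ of definite size. There $u>0$ solves a linear heat equation with bounded potential, by \eqref{u}. The parabolic Harnack inequality bounds $u(z,t)$ by a multiple of the infimum of $u$ on a ball of definite size around $z$ at a slightly later time. Lemma \ref{spread} and \eqref{I} then give
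\begin{equation}\label{small}
u(z,t)\leq C(D,\rho)I_{i}(D+2)\leq C(D,\rho)e_{i}.
\end{equation}
Where $\rr<\rho$, we have $|R|\leq C\rho\,\rr^{-3}$. By Lemma \ref{L3},
\[
\limsup_{i\to\infty}\int_{-D}^{D}\int_{B(y_{i},t,D)}|R|\,dg_{t}^{i}\,dt\leq C(D)\rho,
\]
and $\rho>0$ is arbitrary.

\claim{Step 4} Passage to the limit.

Let $(X,d,y)$ be a static limit of the sequence. By \eqref{u} and \eqref{small}, the tensors $e_{i}^{-1}\psi_{i}^{*}Rc(g_{t}^{i})$ are locally bounded on $\cR\times\mathbb{R}$. They satisfy the Lichnerowicz heat equation and the contracted Bianchi identity for the metrics $\psi_{i}^{*}g_{t}^{i}\to g$. Since $A_{i}/e_{i}\to0$, a subsequence converges smoothly to an admissible tensor $h$, and $e_{i}^{-1}\psi_{i}^{*}u\to\tr h$. By \eqref{I}, $\tr h(\cdot,1)\geq1$ on $B(y,1)\cap\cR$, so $h\not\equiv0$.

Let $r\geq1$ and $\alpha<\inf_{B(y,r)}\tr h(\cdot,r^{2})$. By Proposition \ref{static}$(ii)$, there is a ball $B(z,2cr)\subseteq B(y,r)\cap\cR$. For large $i$, we have $u(\cdot,r^{2})\geq\alpha e_{i}$ on $B(\psi_{i}(z),r^{2},cr)$. By Proposition \ref{static}$(i)$ and Lemma \ref{spread} on $[r^{2},4r^{2}]$,
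\[
e_{i}\geq I_{i}(2r)\geq c'r^{2}\alpha e_{i},
\]
with $c'$ independent of $r$. Thus $\inf_{B(y,r)}\tr h(\cdot,r^{2})\leq Cr^{-2}$ for all $r\geq1$, contradicting Theorem \ref{liouville}.
\end{proof}

\section{Noncollapsed Points are Regular}

\begin{lem}\label{good}
For $v,\delta>0$ there is $\vartheta\in(0,\frac12)$ such that the following holds. If a flow on $[-1,0]$ satisfies $Rc\geq-g$ and $|B(x,0,1)|_{g_{0}}\geq v$, then there are $r\in[\vartheta,\frac12]$ and $y\in B(x,0,r)$ with $R(y,0)\leq\delta r^{-2}$.
\end{lem}

\begin{proof}
Take counterexamples with $\vartheta_{i}\to0$. Their final slices subconverge to a noncollapsed Ricci limit space. After rescaling by suitable $r_{i}\geq\vartheta_{i}$ tending slowly to zero, they converge to a tangent cone of this space at the basepoint. By Lemma \ref{reg}$(i)$ and Theorem \ref{pseudo}, near each regular point of the cone the rescaled flows subconverge smoothly to a local Ricci flow on some interval $(-\tau,0]$. This flow has $Rc\geq0$, and its final slice has $Rc(V,V)=0$. By Lemma \ref{cone}, $Rc=0$ at time $0$. Choosing a regular point at distance less than $1$ from the vertex gives a contradiction.
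\end{proof}

Given a flow on $[0,T)$ and $x\in M$, let $(\nu_{t})_{t<T}$ be a conjugate heat kernel based at the singular time, that is, a limit of $\nu_{x,t_{j};t}$ for some $t_{j}\nearrow T$ \cite[Section 3]{H}. We use Bamler's description of its tangent flows \cite[Theorems 2.37, 2.18]{B3}. For any $\tau_{i}\searrow0$, a subsequence of $(\tau_{i}^{-1}g_{T+\tau_{i}t},\nu_{T+\tau_{i}t})$ converges to a metric soliton. The metrics and the densities converge smoothly on its regular part, which has full measure in each slice. The regular parts of the slices, with metrics divided by $|t|$, are all isometric as weighted manifolds.

Let $\pi_{t}$ denote the distribution of the function $(T-t)R(\cdot,t)$ with respect to $\nu_{t}$. Along the subsequence above, there is therefore a single probability measure $\pi$ on $\mathbb{R}$ such that
\begin{equation}\label{law}
\pi_{T-\theta_{i}\tau_{i}}\rightharpoonup\pi\quad\text{whenever $\theta_{i}$ stays in a compact subset of $(0,\infty)$}.
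\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3}]
All times below are close to $T$, and we assume $\epsilon\leq1$.

\claim{Claim 1} There is $K_{0}=K_{0}(v)\geq1$ with $\nu_{t}(B(x,t,K_{0}\sqrt{T-t}))\geq\frac34$.

Divide $[t,t_{j}]$ at the times $T-2^{-k}(T-t)$. On each piece $[a,b]$, the flow is $(v,\sqrt{T-b})$-controlled at $x$, and $b-a\leq T-b$. Summing the estimates of Lemma \ref{drift}$(i)$ gives $d_{W_{1}}^{g_{t}}(\nu_{x,t_{j};t},\delta_{x})\leq C(v)\sqrt{T-t}$. Let $j\to\infty$ and use Markov's inequality. $\square$

\claim{Claim 2} Let $\delta\in(0,1)$ and $\epsilon\leq\epsilon(v,\delta)$. For every $t$ close to $T$, there is $y\in B(x,t,K_{0}\sqrt{T-t})$ with $R(y,t)\leq\delta/(T-t)$.

Let $\delta'$ be the constant of Theorem \ref{thm4} for $K=2K_{0}$ and $\eta=\delta/4n$. Let $\vartheta$ be the constant of Lemma \ref{good} for $v,\delta'$, and assume $\epsilon\leq\delta'\vartheta^{2}$. For small $\tau>0$, put $t'':=T-\vartheta^{2}\tau$. On $[t''-\tau,t'']$ we have $Rc\geq-\delta'\tau^{-1}g$, and the volume bound at $x$ holds for all radii up to $\sqrt{\tau}$.

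Lemma \ref{good} gives $r\in[\vartheta\sqrt{\tau},\frac12\sqrt{\tau}]$ and a point of $B(x,t'',r)$ where $R(\cdot,t'')\leq\delta'r^{-2}$. Put $t':=t''-r^{2}$, so that $r^{2}\leq T-t'\leq2r^{2}$. Theorem \ref{thm4} at scale $r$ gives $(T-t')R(\cdot,t')\leq\delta/2$ on $B(x,t',K_{0}\sqrt{T-t'})$. By Claim 1,
\[
\pi_{t'}((-\infty,\delta/2])\geq\tfrac34,\qquad\text{where }\vartheta^{2}\tau\leq T-t'\leq\tau.
\]
If the claim failed at times $T-\tau_{i}\nearrow T$, then Claim 1 would also give $\pi_{T-\tau_{i}}((-\infty,\delta))\leq\frac14$. By \eqref{law}, we would have both $\pi((-\infty,\delta/2])\geq\frac34$ and $\pi((-\infty,\delta))\leq\frac14$, which is impossible. $\square$

Now apply Theorem \ref{thm4} at time $s$ and scale $r=\sqrt{(T-s)/2}$, using Claim 2 at time $s+r^{2}$. It follows that for any $K$ and $\eta$, if $\epsilon\leq\epsilon(v,K,\eta)$, then for all $s$ close to $T$,
\begin{equation}\label{smallric}
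|Rc|(\cdot,s)\leq\frac{\eta}{T-s}\quad\text{on }B(x,s,K\sqrt{T-s}).
\end{equation}

We next fix the constants. By the Cheeger--Gromov--Taylor injectivity radius estimate, there is $c_{1}(v)\in(0,1)$ such that $\rr(x,t)\geq r$ and $|B(x,t,r)|_{g_{t}}\geq vr^{n}$ imply
\[
|B(x,t,c_{1}r)|_{g_{t}}\geq(1-\delta_{0}/2)\,\omega_{n}(c_{1}r)^{n}.
\]
Define $\theta\in(0,1)$ by $\delta_{0}c_{1}\theta^{-1/2}=2\epsilon_{P}^{-1}$, and put $K:=2\theta^{-1/2}$. Choose $\eta>0$ with $\theta^{-\eta}\leq2$ and $\theta^{2n\eta}(1-\delta_{0}/2)\geq1-\delta_{0}$. Finally, choose $\epsilon\leq\min\{\eta,\delta_{0}\theta/4,\epsilon_{P}^{2}\}$ so that \eqref{smallric} holds. These choices depend only on $n$ and $v$.

\claim{Claim 3} Put $\beta(t):=\rr(x,t)/\sqrt{T-t}$. If $T-t'=\theta(T-t)$, then $\beta(t')\geq2\epsilon_{P}^{-1}\min\{\beta(t),1\}$.

Let $r:=\min\{\rr(x,t),\sqrt{T-t}\}$. For $s\in[t,t']$, the lower Ricci bound gives $B(x,t,r)\subseteq B(x,s,2r)\subseteq B(x,s,K\sqrt{T-s})$. By \eqref{smallric}, $\theta^{2\eta}g_{t}\leq g_{t'}\leq\theta^{-2\eta}g_{t}$ on $B(x,t,r)$. With $r':=\theta^{-\eta}c_{1}r$, we obtain
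\[
|B(x,t',r')|_{g_{t'}}\geq\theta^{n\eta}|B(x,t,c_{1}r)|_{g_{t}}\geq(1-\delta_{0})\omega_{n}(r')^{n}.
\]
Also $Rc(g_{t'})\geq-\delta_{0}(r')^{-2}g_{t'}$. Lemma \ref{reg}$(i)$ gives $\rr(x,t')\geq\delta_{0}c_{1}r$, as claimed. $\square$

Iterating Claim 3, we reach a time $t$ with $\beta(t)\geq\epsilon_{P}^{-1}$. Theorem \ref{pseudo} at scale $\epsilon_{P}^{-1}\sqrt{T-t}$ then bounds $|Rm|$ on $B(x,t,\sqrt{T-t})\times[t,T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{mono}, the diameter of $g_{t}$ is bounded. Volume comparison and \eqref{vol} give $v>0$ with $|B(x,t,r)|_{g_{t}}\geq vr^{n}$ for all $x,t$ and $r\leq1$. Theorem \ref{thm3} therefore applies at every point of the compact manifold $M$.
\end{proof}

\section{The Rate of Collapse}

We need two further results.

\begin{thm}[{\cite[Theorems 2.4, 2.5, 2.16]{B3}}]\label{Fstatic}
Let $(M_{i},(g_{t}^{i})_{t\in(-T_{i},0]},x_{i})$ be flows with $T_{i}\to\infty$ and $\mathcal{N}_{x_{i},0}(1)\geq-Y$. Suppose $\int_{-D}^{0}\int|Rc|^{2}\,d\nu_{x_{i},0;t}\,dt\to0$ for each $D$. Then a subsequence $\mathbb{F}$-converges to a static metric flow. Its regular part is a product $\cR\times(-\infty,0)$, with $\cR\neq\emptyset$ and a time-independent metric, and the convergence is smooth there.
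\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{An}; see also \cite{K}}]\label{gromov}
If a complete $n$-manifold has $Rc\geq-Ag$ and $R\geq\Lambda>0$, then $|B(x,r)|\leq C(n)\Lambda^{-1}r^{n-2}$ whenever $Ar^{2}\leq c(n)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm2}]
The function $e^{-nAt}|M|_{g_{t}}$ is nonincreasing, so it tends to zero by Theorem \ref{thm1}.

Suppose the scalar curvature bound fails. Since $R\geq-nA$, there are $(x_{i},t_{i})$ with $t_{i}\nearrow T$ and $(T-t_{i})R(x_{i},t_{i})\to0$. Choose $r_{i}\to0$ with $(T-t_{i})/r_{i}^{2}\to0$ and $r_{i}^{2}R(x_{i},t_{i})\to0$. Put $g_{t}^{i}:=r_{i}^{-2}g_{t_{i}+r_{i}^{2}t}$. Perelman's entropy monotonicity \cite{P} bounds the Nash entropies of these flows from below. Since $\Box R=2|Rc|^{2}$,
\[
2\int_{-D}^{0}\int|Rc(g_{t}^{i})|^{2}\,d\nu_{x_{i},0;t}\,dt\leq r_{i}^{2}\big(R(x_{i},t_{i})+nA\big)\to0,
\]
so Theorem \ref{Fstatic} applies.

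By considering a small ball in $\cR$, we find $\rho>0$ with the following property. For each $\tau>0$ and all large $i$, some ball of radius $\rho$ in $(M,g_{-\tau}^{i})$ has $|Rm|\leq\rho^{-2}$ and volume at least $\frac12\omega_{n}\rho^{n}$. Take $\tau=\frac12(\epsilon_{P}\rho)^{2}$, where $\epsilon_{P}=\epsilon_{P}(\omega_{n}/2)$, and fix $i$ so large that also $(T-t_{i})/r_{i}^{2}<\tau$. Theorem \ref{pseudo} bounds the curvature on a fixed open subset of $M$ up to time $T$. The volume of this subset stays away from zero, a contradiction. Hence $R\geq c/(T-t)$ near time $T$.

Finally, fix $r>0$ with $Ar^{2}\leq c(n)$, and cover $M$ by finitely many balls $B(p_{k},0,e^{-AT}r)$. By \eqref{mono}, the balls $B(p_{k},t,r)$ cover $M$ for every $t$. Theorem \ref{gromov} with $\Lambda=c/(T-t)$ gives $|M|_{g_{t}}\leq C(T-t)$.
\end{proof}

\end{document}
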